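\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Delocalization of random band matrices with fixed band width\\ in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

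\begin{abstract}
We study complex Gaussian band matrices on the torus $(\Z/L\Z)^d$, $d\ge3$, whose band width $W$ is a large constant independent of $L$. With $N=L^d$, we prove a local semicircle law in the bulk down to the spectral scale $(\log N)^C/N$. As $L\to\infty$, all but a vanishing fraction of the mass of the bulk eigenvectors is carried by entries of squared modulus at most $(\log N)^{C}/N$. The corresponding operator on $\Z^d$ has purely absolutely continuous spectrum in the bulk. Earlier delocalization results in these dimensions required $W\ge L^\e$.
\end{abstract}

\tableofcontents

\section{Introduction}

A random band matrix $H=(H_{xy})$ is a Hermitian matrix indexed by a $d$-dimensional torus of side $L$. Its entries are independent, centered, and vanish when $|x-y|$ is much larger than the \emph{band width} $W$. The bulk eigenvectors are expected to be delocalized once $W$ exceeds a critical value $W_c$. The conjectured value is $W_c\sim\sqrt L$ for $d=1$, $W_c\sim\sqrt{\log L}$ for $d=2$, and $W_c\sim1$ for $d\ge3$. This paper concerns the last case.

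Yang, Yau and Yin \cite{YYY1,YYY2} used the $T$-expansion to prove a local law, and the delocalization of most bulk eigenvectors, for $d\ge8$ and $W\ge L^\e$. Flow methods later gave delocalization for $W\ge L^{1/2+\e}$ in $d=1$ \cite{YY,ER}, and for $W\ge L^\e$ in $d=2$ \cite{DYYY2} and $d\ge3$ \cite{DYYY3}. Lai and Yang \cite{LY} reached $W\ge(\log L)^{1+\e}$ in $d=2$, and they expect their method to cover polylogarithmic band widths in $d\ge3$. In all these results $W$ tends to infinity with $L$. For a different model, the Anderson model on $\Z^d$, $d\ge 3$, with a weak uniformly distributed potential, a recent preprint of OpenAI \cite{O} obtains purely absolutely continuous spectrum on an interval near the band edge.

Here we remove the dependence of $W$ on $L$, for every $d\ge3$ and on every compact subinterval of $(-2,2)$.

\subsection{The model and main results}

Put $n=W^d$ and divide $\Z^d$ into the \emph{blocks} $[a]=Wa+\{0,\dots,W-1\}^d$. Distances are measured in the $\ell^\infty$ norm.

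\begin{assumption}[Variance profile]\label{ass}
The matrix $S=(s_{xy})_{x,y\in\Z^d}$ is nonnegative, symmetric, invariant under translations by $W\Z^d$, and has row sums $1$. For a constant $c_0>0$:
\begin{itemize}
\item[(i)] $s_{xy}\le(c_0n)^{-1}\mathbf 1(|x-y|\le W/c_0)$;
\item[(ii)] $s_{xy}\ge c_0/n$ if $x$ and $y$ lie in the same block;
\item[(iii)] $\sum_{x\in[a],y\in[b]}s_{xy}\ge c_0n$ if $a$ and $b$ are nearest neighbors.
\end{itemize}
\end{assumption}

This covers the usual block profile. It also covers $s_{xy}\propto f((x-y)/W)$ for any even, bounded, compactly supported $f\ge0$ that is bounded away from zero on $[-1,1]^d$.

Let $L\ge W^2$ be a multiple of $W$, let $N=L^d$, and project $S$ to $(\Z/L\Z)^d$. The entries of $H=H^*$ are independent up to symmetry, centered and Gaussian, with $\E|H_{xy}|^2=s_{xy}$, and $\E H_{xy}^2=0$ for $x\ne y$. We write $G(z)=(H-z)^{-1}$, and $(\lambda_k,\psi_k)$ for the eigenvalues and normalized eigenvectors. The Stieltjes transform of the semicircle law is $m(z)$.

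In the next three theorems, $d\ge3$ and $\kappa\in(0,1)$ are fixed, $C_*,c_*>0$ are absolute constants, and
\[
W\ge W_0(d,\kappa,c_0).
\]
There is no upper bound on $L$.

\begin{theorem}[Local law]\label{thm:law}
Let $\mathbf D_L$ be the set of $z$ with $|\re z|\le2-\kappa$ and $(\log N)^{C_*}/N\le\im z\le W^{-d}$. For every $z\in\mathbf D_L$ and every block $a$, the average $G_{[a]}=n^{-1}\sum_{x\in[a]}G_{xx}(z)$ satisfies
\begin{equation}\label{law}
\E\min\{|G_{[a]}-m(z)|,1\}+\E|\im G_{[a]}-\im m(z)|\le W^{-c_*}+(N\im z)^{-c_*}.
\end{equation}
Moreover, for fixed $W$,
\begin{equation}\label{UI}
\lim_{\lambda\to\infty}\ \sup_{L,\ z\in\mathbf D_L,\ x}\Big\{\E\big[\im G_{xx}\,\mathbf 1(\im G_{xx}>\lambda)\big]+\P(\im G_{xx}<\lambda^{-1})\Big\}=0.
\end{equation}
\end{theorem}

\begin{theorem}[Delocalization]\label{thm:deloc}
For fixed $W$,
\begin{equation}\label{deloc}
\lim_{L\to\infty}\E\,\frac1N\sum_{|\lambda_k|\le2-\kappa}\ \sum_x|\psi_k(x)|^2\,\mathbf 1\Big(|\psi_k(x)|^2>\frac{(\log N)^{C_*+1}}N\Big)=0.
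\end{equation}
Furthermore, for every $L$ and every deterministic $f$ with values in $[-1,1]$ that is constant on blocks,
\begin{equation}\label{que}
\E\,\frac1N\sum_{|\lambda_k|\le2-\kappa}\Big|\sum_xf(x)\Big(|\psi_k(x)|^2-\frac1N\Big)\Big|^2\le W^{-c_*}.
\end{equation}
\end{theorem}

\begin{theorem}[Extended states]\label{thm:ac}
Let $H$ be the operator on $\ell^2(\Z^d)$ with variance profile $S$. Almost surely, its spectrum contains $(-2+\kappa,2-\kappa)$ and is purely absolutely continuous there.
\end{theorem}

By \eqref{deloc}, a typical bulk eigenvector occupies the whole volume up to logarithmic factors. By \eqref{que}, most bulk eigenvectors have localization length of order $L$. In this sense the conjecture $W_c\sim1$ holds.

For fixed $W$, a large torus contains arbitrarily atypical neighborhoods. A local law therefore cannot hold at all sites simultaneously, as it does in \cite{YYY2,DYYY3}. We do not prove the off-diagonal diffusion profile obtained there, nor bulk universality. We treat only complex Gaussian entries and profiles of finite range.

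\subsection{Main ideas}\label{sec:ideas}

As in the block reduction of \cite{FYY}, we split off a GUE component from each diagonal block. We reveal it gradually, and represent the unrevealed variance $\sigma$ by a self-consistent damping of size $\sigma$. Along the random characteristics of \cite{vSW}, the resolvent is a martingale. By Ward's identity, the squared norms of its blocks are the conductances of a Dirichlet form. A lower bound on this form gives, by Nash's argument, an upper bound on the $\ell^4$ norms of the rows of the resolvent. This bound and the Sobolev inequality, which needs $d\ge3$, make the noise in the Dirichlet form small.

Since $L$ is arbitrary, the noise will be atypical in some boxes. There we substitute a typical sample and record the discrepancy. We restore the true entries at a much smaller value of $\sigma$, when they have become a perturbation of comparatively low rank.

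This architecture is that of \cite{O}. In particular, the following all appear there for the Anderson model:
\begin{itemize}
\item the division into damped, undamped and pending sites, with the associated decay estimate and multiscale bookkeeping;
\item the three resolvent controls (G2)--(G4) below, and the self-consistent reset;
\item the removal of a narrow spectral window in the final comparison.
\end{itemize}
Fourth moments of resolvent rows were used earlier in \cite{BDH}. We use no result of \cite{O}, and we prove all the estimates we need. What is added here is a continuous-time argument for matrix blocks, uniform in $n$ and allowing nonsymmetric conductances; a repair procedure with rank-one steps; and the continuation down to $\sigma=(\log N)^C/N$. The last of these, together with the uniform integrability \eqref{UI}, gives access to eigenvectors in finite volume.

Section \ref{sec:tools} collects the tools. Section \ref{sec:constr} states three lemmas and combines them into the main construction. They are proved in Sections \ref{sec:flow}--\ref{sec:init}, and the theorems are deduced in Section \ref{sec:final}.

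Constants $c,C$, and those in $\lesssim$ and $\asymp$, may depend on $d,\kappa,c_0$. We choose, in this order, a small absolute constant $\theta$, a small $\sigma_0\le c_0/2$, a large $D$, and a large $W_0$. Constants do not depend on $\sigma_0$, except in Section \ref{sec:init}.

\section{Basic tools}\label{sec:tools}

\subsection{States and their Dirichlet forms}

Let $\Lambda$ be the torus of blocks, of side $\ell=L/W$. For a matrix $X$, we denote its $n\times n$ blocks, block rows and block columns by $X_{ab}$, $X_{a\cdot}$ and $X_{\cdot a}$. Put
\[
\langle X\rangle=n^{-1}\tr X,\qquad |X|^2=n^{-1}\tr X^*X,\qquad\text{so that}\quad |XY|\le\|X\||Y|\le\sqrt n\,|X||Y|.
\]
Functions on $\Lambda$ are identified with diagonal matrices. A \emph{GUE block of variance $s$} is an $n\times n$ GUE matrix $V$ with entry variance $s/n$. It satisfies $\E VXV=s\langle X\rangle$ and $\E|\tr VX|^2=s|X|^2$. Fix $r\lesssim1$ such that $H_{ab}=0$ for $|a-b|>r/2$.

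Fix $|E|\le2-\kappa/2$ and put $m=m(E+\mathrm i0)$. Then $|m|=1$ and $m^2+Em+1=0$. Fix also a final scale $\sigma_*$ with $(\log N)^{C_*}/N\le\sigma_*\lesssim1/n$, where $C_*=5/\theta$.

\begin{definition}[States]
A state consists of a set $A\subset\Lambda$ of \emph{active} blocks, numbers $\sigma_a>0$ and $\zeta_a\in\mathbb C_+$ for $a\in A$, and a Hermitian matrix $K$. We require $K_{ab}=0$ for $|a-b|>r$, and $\|K_{ab}\|\le C_0$ for distinct $a,b\in A$, where $C_0=C_0(c_0)$. The other blocks are \emph{closed}, and $\zeta=0$ on them. We set
\[
\mathbf G=(K-E-\zeta)^{-1},\qquad G=1_A\mathbf G1_A,
\]
and, for $a,b\in A$,
\[
g_a=\langle G_{aa}\rangle,\quad u_a=\im g_a,\quad\gamma_a=\im\zeta_a,\quad\mu_a=\gamma_au_a,\quad T_{ab}=|G_{ab}|^2,\quad B_{ab}=\langle G_{ab}G_{ba}\rangle.
\]
The state is \emph{tuned} if $\zeta_a=\sigma_ag_a$ for all $a\in A$.
\end{definition}

The kernel of $K-E-\zeta$ consists of eigenvectors of $K$ that vanish on $A$, and it equals the kernel of the adjoint. If it is nontrivial, we invert on its orthogonal complement. For $G$, this amounts to replacing $E$ by $E+\mathrm i0$.

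Ward's identity $\im G=G\gamma G^*=G^*\gamma G$ gives
\begin{equation}\label{ward}
\sum_bT_{ab}\gamma_b=\sum_bT_{ba}\gamma_b=u_a,\qquad\|\cG\|\le1,\quad\text{where }\cG=\gamma^{1/2}G\gamma^{1/2}.
\end{equation}
With the conductances $\mathsf c_{ab}=\gamma_aT_{ab}\gamma_b$, define for real $\phi$ on $A$
\begin{equation}\label{form}
\cE(\phi)=\frac12\sum_{a,b}\mathsf c_{ab}(\phi_a-\phi_b)^2=\frac12\big|[\phi,\cG]\big|^2=\langle\phi,\mu\phi\rangle-\langle\gamma\phi,T\gamma\phi\rangle.
\end{equation}
Let $\cL$ be the symmetric matrix of this form. For $U\subset\Lambda$, let $\cE_U$ be the first sum in \eqref{form} restricted to $a,b\in U$.

To each scale $\sigma\in[\sigma_*,2\sigma_0]$ we attach the parameters
\[
M=\frac n\sigma,\qquad q=M^{-1/3}+(N\sigma)^{-1/2},\qquad\e=q^\theta,\qquad\beta=\sigma^{1/2}+\e^{1/2},\qquad R=\lceil M^5\rceil.
\]
Our choice of $C_*$ ensures that $\e\le(\log M)^{-2}$.

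\begin{definition}[Admissible states]\label{def:adm}
A state is admissible at scale $\sigma$ if the following hold.
\begin{itemize}
\item[(i)] For $a\in A$, we have $\sigma/2\le\sigma_a\le\sigma$, and both $g_a$ and $\zeta_a/\sigma_a$ are within $\frac12\im m$ of $m$.
\item[(ii)] For $a\in A$, we have $\|T_{a\cdot}\|_2^2\le4Mq$ and $\|T_{\cdot a}\|_2^2\le4Mq$.
\item[(iii)] $|A|\ge|\Lambda|/2$, and every hole has at most $M^3$ blocks. A \emph{hole} is a connected component of $A^c$, where blocks at distance at most $2r$ are joined.
\end{itemize}
\end{definition}

For such a state, $\gamma_a\asymp\sigma$, $u_a\asymp1$, $\|G\|\lesssim1/\sigma$, and all row and column sums of $T$ are of order $1/\sigma$. Hence, for any block column $y$,
\begin{equation}\label{key}
\sum_i(T_{ai}+T_{ia})|(Gy)_i|^2\lesssim(Mq)^{1/2}\,\max_i|(Gy)_i|\,|Gy|\lesssim nq^{1/2}\sigma^{-2}|y|^2.
\end{equation}
Here we used Cauchy--Schwarz and $\|G_{i\cdot}\|^2\lesssim n/\sigma$. The same bound holds for $G^*$.

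We compare $\cE$ with the reference forms
\[
\cR_U(\phi)=\min_{h:U\to\mathbb R}\Big\{\sigma\sum_{a\in A\cap U}(\phi_a-h_a)^2+\|\nabla h\|_{\ell^2(U)}^2\Big\},\qquad\cR=\cR_\Lambda.
\]
The set $U$ will be a box with comparable sides, possibly wrapping around the torus. Let $h_U$ be the mean of $h$ on $U$. Since $2d/(d-2)\le6$, the discrete Sobolev inequality gives
\begin{equation}\label{sob}
\|h-h_U\|_{\ell^6(U)}\lesssim\|\nabla h\|_{\ell^2(U)}.
\end{equation}
Thus, for $j$ supported in $A\cap U$ with $\sum_aj_a=0$,
\begin{equation}\label{dual}
\langle j,\phi\rangle^2\lesssim\big(\sigma^{-1}\|j\|_2^2+\|j\|_{6/5}^2\big)\cR_U(\phi).
\end{equation}
Let $\Theta=(\nabla^*\nabla)^{-1}$ on functions on $\Lambda$ with zero sum. The form dual to $\cR$ is $\sigma^{-1}+\Theta$, and $\langle j,\Theta j\rangle\lesssim\|j\|_{6/5}^2$.

\subsection{Locality}

The next lemma is a Combes--Thomas estimate whose weight is constant across holes.

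\begin{lemma}\label{lem:CT}
In an admissible state, suppose that $(K-E-\zeta)y$, or $(K-E-\bar\zeta)y$, vanishes outside $X\subset\Lambda$. Then
\[
\|y_a\|\lesssim e^{-c\dist(a,X)/M^4}\|1_Ay\|\qquad(a\in A).
\]
In particular, $|G_{ab}|\lesssim Me^{-c|a-b|/M^4}$. If a second admissible state, with $A'\subset A$, differs from the first only within $X$, then
\[
|G'_{ab}-G_{ab}|\lesssim Me^{-c(\dist(a,X)+\dist(b,X))/M^4}\qquad(a,b\in A').
\]
\end{lemma}

\begin{proof}
Give a step of length at most $r$ cost $1$ if both its ends are active, and cost $0$ otherwise. Let $F_a$ be $c_1\sigma$ times the least cost of a path from $X$ to $a$. By (iii), $F_a\ge c\dist(a,X)/M^4-1$. The commutator $[e^{2F},K]$ involves only pairs of distinct active blocks. Since $F=0$ on $X$,
\[
\im\langle e^{2F}y,(K-E-\zeta)y\rangle=\im\langle y,(K-E-\zeta)y\rangle.
\]
Therefore $\sum_a\gamma_ae^{2F_a}\|y_a\|^2\le\sum_a\gamma_a\|y_a\|^2+Cc_1\sigma\|1_Ae^Fy\|^2$. For small $c_1$, this proves the first claim. For the last claim, apply the first in the second state to the columns of $\mathbf G'-\mathbf G$ and of its adjoint, and take the geometric mean of the two bounds.
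\end{proof}

At scale $\sigma$, divide $\Lambda$ into boxes $Q$ with sides between $R$ and $2R$. If $\ell<R$, use the single box $\Lambda$. Let $Q^\circ$ and $U=U_Q$ be the neighborhoods of $Q$ of radii $R/2$ and $R$. Color the boxes with $O(1)$ colors so that boxes of one color are more than $10R$ apart.

A \emph{move} at $Q$ will change the state only within $Q^\circ$. A \emph{round} consists of moves at all boxes of one color, performed one after another.

By Lemma \ref{lem:CT}, a move changes entries outside $U\times U$ by exponentially small amounts. Summed over a round, these contributions to the entry $(a,b)$ are at most $e^{-cM-c|a-b|/M^4}$. We call errors of this size \emph{negligible}, and omit them. They are harmless for Dirichlet forms too. Indeed, write $\phi_a-\phi_b=(\phi_a-h_a)+(h_a-h_b)+(h_b-\phi_b)$ and expand $h_a-h_b$ along a shortest path. This shows that negligible conductances contribute at most $e^{-cM}\cR(\phi)$.

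\subsection{Martingale estimates}

The \emph{rate} of a continuous martingale $X$ in a Hilbert space is the time derivative of its total quadratic variation. For a $k\times k$ matrix martingale, the \emph{operator rate} is the larger of $\|\dd X\,\dd X^*\|/\dd t$ and $\|\dd X^*\dd X\|/\dd t$. If $X_0=0$ and the rate is at most $v$, then
\begin{equation}\label{mart}
\P\Big(\sup_{t\le\tau}\|X_t\|>x\sqrt{v\tau}\Big)\le Ce^{-cx^2}.
\end{equation}
The same holds for the operator norm and operator rate, with $C$ replaced by $Ck$. Both bounds are standard. It\^o's formula gives $\E\|X_\tau\|^{2p}\le(Cpv\tau)^p$ in the first case and $\E\tr(X_\tau^*X_\tau)^p\le k(Cpv\tau)^p$ in the second, and one then applies Doob's inequality.

We use \eqref{mart} with $x\asymp1/\e$, with $k\le M^C$, and for at most $M^C$ martingales at a time. \emph{With high probability} means outside an event of conditional probability at most $e^{-c/\e^2}$, given the past.

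\section{The main construction}\label{sec:constr}

\subsection{Good states and moves}

\begin{definition}[Good states]
A tuned admissible state has \emph{bounds} $(\delta,\mathfrak t,\mathfrak b,\varrho)$ if:
\begin{itemize}
\item[(G1)] $|g_a-m|\le\delta$ for $a\in A$;
\item[(G2)] $\|T_{a\cdot}\|_2^2\le\mathfrak t$ and $\|T_{\cdot a}\|_2^2\le\mathfrak t$ for $a\in A$;
\item[(G3)] $\|B\|\le\mathfrak b$;
\item[(G4)] $\cL^{-1}\le\mu^{-1}+\mathfrak b+\varrho\Theta$, as forms on functions on $A$ with zero sum.
\end{itemize}
It is \emph{good} if $\delta\le\frac14\im m$, $\mathfrak t\le2Mq$, $\mathfrak b\le2\beta/\sigma$ and $\varrho\le2\varrho_0$. The constant $\varrho_0$ comes from Lemma \ref{lem:init}.
\end{definition}

A good state satisfies $\cR\lesssim\cE$, by duality. It also satisfies
\begin{equation}\label{nash}
\sigma\langle w,Tw\rangle\le C\Big(\beta\|w\|_2^2+\sigma\|w\|_{6/5}^2+\frac{\langle u,w\rangle^2}{|\Lambda|}\Big)\qquad\text{for all }w\in\mathbb R^A.
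\end{equation}
To see this, first let $w\perp u$, and put $\phi=w/\gamma$ and $j=\mu\phi=uw$. Then \eqref{form}, (G4) and the inequality $\cE(\phi)\ge2\langle j,\phi\rangle-\langle j,\cL^{-1}j\rangle$ give
\[
\langle w,Tw\rangle\le\mathfrak b\|j\|_2^2+\varrho\langle j,\Theta j\rangle.
\]
For general $w$, subtract $\gamma\langle u,w\rangle/\langle u,\gamma\rangle$. By \eqref{ward}, this lowers $\langle w,Tw\rangle$ by $\langle u,w\rangle^2/\langle u,\gamma\rangle$. It increases $\ell^p$ norms by at most a constant factor.

Write $H=H^0+H^1$, where $H^1$ is block diagonal with independent GUE blocks of variance $\sigma_0$, and $H^0$ is independent of $H^1$. Realize each block of $H^1$ as the endpoint of a matrix Brownian motion. Along with the state we keep a set $\cP$ of \emph{pending} blocks, and we maintain the following property.

\begin{itemize}
\item[(P)] If $a,b\notin\cP$, then $K_{ab}=H_{ab}$, unless $a=b\in A$. Given the past, the matrices $H_{aa}-K_{aa}$ for $a\in A\setminus\cP$ are independent GUE blocks of variances $\sigma_a-\sigma_*$.
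\end{itemize}

When a move needs noise at an active block outside $\cP$, it reads the next part of that block's Brownian motion. At a pending block, it uses fresh auxiliary noise. If a move \emph{fails}, all blocks of $U$ become pending. There are two kinds of moves, and both preserve (P).

\medskip\noindent\textbf{Flow move.} Suppose that $\sigma_i=\sigma$ on $Q\cap A$, and let $\tau\le\min\{\e^4,1-\sigma_*/\sigma\}$. For $0\le t\le\tau$ and $i\in Q\cap A$, run
\begin{equation}\label{flow}
\dd K_{ii}=\dd V_i,\qquad\dd\zeta_i=-\sigma g_i\,\dd t,\qquad\sigma_i(t)=\sigma(1-t).
\end{equation}
Here $V_i(t)$ is a matrix Brownian motion of variance $\sigma t$. The move succeeds if the estimates of Section \ref{sec:flow} hold. If it fails, we replace its outcome by an independent one conditioned on success.

\medskip\noindent\textbf{Repair move.} If $Q$ contains between $1$ and $1/\e$ pending blocks, we try to close them, together with some other blocks of $Q^\circ$, and to give their rows and columns the true values. The procedure is described in Section \ref{sec:repair}. On success, the blocks of $Q$ leave $\cP$. On failure, we restore the state from before the move. If $Q$ contains no pending blocks, or more than $1/\e$, we do nothing.

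\medskip
At the end of each round we adjust $\zeta$ so that the state is tuned again.

\begin{lemma}[Initial state]\label{lem:init}
At scale $\sigma=\sigma_0+\sigma_*$ there is a state with $A=\Lambda$ and $\sigma_a=\sigma$ that satisfies (P) and has bounds $(\e,Mq,\beta/\sigma,\varrho_0)$, where $\varrho_0=\varrho_0(d,\kappa,c_0)$. It is built by inspecting the blocks in a fixed order. Each block becomes pending with conditional probability at most $e^{-1/\e}$.
\end{lemma}

\begin{lemma}[Flow round]\label{lem:flow}
In a round of flow moves started from a good state, each move fails with conditional probability at most $e^{-1/\e}$. Whichever moves fail, the resulting tuned state has bounds
\begin{equation}\label{cost}
\big(\delta+C\e^5,\quad\mathfrak t+C\beta\e^4Mq,\quad\mathfrak b+C\beta^2\e^4/\sigma,\quad(1+C\e^5)\varrho\big).
\end{equation}
\end{lemma}

\begin{lemma}[Repair rounds]\label{lem:repair}
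Suppose that $R\le\ell$, $\sigma_*\le\sigma^2$ and $n\le1/\e$. Start from a good state with $\sigma_a=\sigma$ whose holes have at most $M^{1/2}$ blocks, and perform one repair round for each color. As long as the state remains good, the conclusions of Lemma \ref{lem:flow} hold for each round. Each move closes at most $M^2$ blocks.
\end{lemma}

In Lemma \ref{lem:repair} we assume that initially $|A|\ge\frac34|\Lambda|$, so that $|A|\ge|\Lambda|/2$ persists.

\subsection{Iteration}

\begin{theorem}[Construction of the final state]\label{thm:state}
Fix $D>0$ and let $W$ be large. There is a random state, good at a scale comparable to $\sigma_*$, with $\sigma_a=\sigma_*$ and $\delta\lesssim n^{-\theta/3}+(N\sigma_*)^{-\theta/2}$. The matrix $K-H$ is supported in the rows and columns of $\cP$, and for every $a\in\Lambda$,
\[
\P(a\in\cP)\le\sigma_*^2n^{-D},\qquad\P(a\notin A)\le n^{-D}.
\]
For fixed $W$, we have $\P(\dist(a,A)>\rho)\to0$ as $\rho\to\infty$, uniformly in $L,E,\sigma_*$ and $a$.
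\end{theorem}

\begin{proof}
Start from Lemma \ref{lem:init}. A \emph{sweep} consists of one flow round for each color, with $\tau=\e^4$. It lowers the scale from $\sigma$ to $(1-\e^4)\sigma$. The last sweep is shortened so that it ends at $\sigma_*$.

Put $\mathfrak a=\lceil20d/\theta\rceil$. Let $M_0$ be the initial value of $M$. Let $M_k$ be the first value of $M$ at the start of a sweep that is at least $M_{k-1}^{\mathfrak a}$, and let $R_k$ be the corresponding value of $R$. Just before that sweep we carry out the rounds of Lemma \ref{lem:repair}, provided that $R_k\le\ell$ and $\sigma_*\le\sigma^2$. We call this the $k$-th repair. Its other hypotheses hold because $1/\e\ge M_{k-1}^{6d}$ and $M_{k-1}^3\le M_k^{1/2}$, and because the total closed fraction is at most $\sum_kM_k^2R_k^{-d}\le1/4$.

\emph{The bounds.} Passing from $\sigma$ to $(1-\e^4)\sigma$ multiplies both $Mq$ and $\beta/\sigma$ by at least $1+\e^4/2$. If $\sigma_0$, and hence $\beta$, is small, this absorbs the cost \eqref{cost} of $O(1)$ rounds. So $\mathfrak t\le Mq$ and $\mathfrak b\le\beta/\sigma$ after every full sweep. The total increase of $\delta$ and of $\log\varrho$ is at most
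\[
C\sum_{\text{sweeps}}\e^5\lesssim\int_{\sigma_*}^{1}\e\,\frac{\dd\sigma}\sigma\lesssim n^{-\theta/3}+(N\sigma_*)^{-\theta/2}.
\]
Thus the state is good throughout, for every outcome of the noise.

\emph{The pending set.} The moves form a deterministic list, and each fails with conditional probability at most $e^{-1/\e}\le M^{-\log M}$. We can therefore mark the moves independently, with these probabilities, in such a way that every failed move is marked. We treat the inspections of Lemma \ref{lem:init} in the same way, and let $\cP_0$ be the set of marked blocks.

Let $\cP_k$ be the union of the boxes $Q$ of the $k$-th repair that satisfy one of two conditions:
\begin{itemize}
\item $Q$ meets the set $U$ of a marked move made after repair $k-1$ and no later than repair $k$;
\item $Q$ contains more than $1/\e$ blocks of $\cP_{k-1}$.
\end{itemize}
By induction, $\cP\subset\cP_k$ after repair $k$. Events $\{a\in\cP_k\}$ at mutual distances greater than $10R_k$ are independent. In the second case above, $Q$ contains $4\mathfrak a$ blocks of $\cP_{k-1}$ at mutual distances greater than $10R_{k-1}$. Hence $p_k=\max_a\P(a\in\cP_k)$ satisfies
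\[
p_k\le M_k^{C}M_{k-1}^{-\log M_{k-1}}+\big((2R_k)^dp_{k-1}\big)^{4\mathfrak a}.
\]
Since $M_k\le2M_{k-1}^{\mathfrak a}$, induction gives $p_k\le M_k^{-D_1}$ for any fixed $D_1\ge12d\mathfrak a$ and large $W$.

Let $k_*$ be the index of the last repair, or $0$ if there is none. We have $\ell^d\ge N^{1/2}\ge\sigma_*^{-1/2}$, so $M_{k_*}^{20d\mathfrak a}\ge1/\sigma_*$. Later moves make a given block pending with probability at most $M_{k_*}^{-D_1}$. For large $D_1$, this gives the bound on $\P(a\in\cP)$.

Repair $k$ can close a block within distance $R_k$ of $a$ only if a nearby box contains a pending block. This has probability at most $M_{k-1}^{-D_1/2}$. Summing over $k$ bounds $\P(a\notin A)$. Finally, after repair $k$ all holes have at most $M_k^3$ blocks. So $\dist(a,A)\le R_k$ at the end, unless a later repair closes a block within distance $R_k$ of $a$. This proves the last claim.
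\end{proof}

\section{Proof of Lemma \ref{lem:flow}}\label{sec:flow}

\subsection{Retuning}

\begin{lemma}\label{lem:tune}
Suppose that an admissible state satisfies $\sigma\|B\|\le1/2$ and $|\zeta_a-\sigma_ag_a|\lesssim\sigma q^{2/5}$. Then it can be tuned by replacing $\zeta$ with $\zeta+x$, where $\|x\|_\infty\le\sigma q^{1/3}$. This changes $g_a$ and $\sigma\|B\|$ by at most $\e^5$, and the quantities in (G2) by at most $\e^5Mq$. It changes $\cE$ and $\mu$ by a factor $1+O(\e^5)$.
\end{lemma}

\begin{proof}
The resolvent expansion gives $g(\zeta+x)=g(\zeta)+Bx+O(\|x\|_\infty^2/\sigma^2)$ in $\ell^\infty$, analytically in $x$. Put $P_{ab}=\sigma_aB_{ab}$. Since $2|B_{ab}|\le T_{ab}+T_{ba}$, \eqref{ward} gives
\[
\sum_b|P_{ab}|\gamma_b\le(1+Cq^{2/5})\gamma_a.
\]
Hence $\|P^k\|_{\infty\to\infty}\lesssim1$ for $k\le k_0=\lceil C\log M\rceil$. In a row of $P^{k_0}$, the entries within distance $k_0R$ of the diagonal have absolute sum at most $(3k_0R)^{d/2}2^{-k_0}$, and the rest are negligible. Thus $\|P^{k_0}\|_{\infty\to\infty}\le1/2$, and $\|(1-P)^{-1}\|_{\infty\to\infty}\lesssim\log M$. The contraction principle now produces $x$.

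The identity $G'-G=G'xG=GxG'$ gives
\[
|g_a'-g_a|\lesssim q^{1/3},\qquad|G'_{ab}-G_{ab}|\lesssim\sqrt n\,q^{1/3},\qquad|G'_{a\cdot}-G_{a\cdot}|\lesssim q^{1/3}\sigma^{-1/2},
\]
and the same for columns. So $\sum_b|G'_{ab}-G_{ab}|^4\lesssim Mq^{4/3}$, which handles (G2). Schur's test handles $B$. For $\cE$, use $[\phi,G']=(1+G'x)[\phi,G](1+xG')$.
\end{proof}

\subsection{One flow move}

Sums over $i$ now run over $Q\cap A$. By It\^o's formula, \eqref{flow} gives
\[
\dd G=-G\,\dd V\,G.
\]
The drifts of $T_{ab}$ and $B_{ab}$ are $\sigma\sum_iT_{ai}T_{ib}$ and $\sigma\sum_iB_{ai}B_{ib}$.

Let $\cF=\cE_U(0)+\cR_U$, which is positive definite modulo constants. We stop the flow when one of the bounds
\begin{equation}\label{stop}
|g_a(t)-g_a(0)|\le q^{1/2},\quad\sigma|G_{a\cdot}(t)-G_{a\cdot}(0)|^2\le\e^2,\quad\|T_{a\cdot}(t)\|_2^2\le3Mq,\quad\cE_U(t)\le2\cF
\end{equation}
is saturated. Here $a$ ranges over $U\cap A$. Throughout, every statement about rows is also made for columns. Before the stopping time the state is admissible. By Schur's test, $T$ and $B$ differ from their values at the start of the round by $O(\e/\sigma)$ in operator norm. The move \emph{succeeds} if all the martingale bounds below hold. We will see that it is then never stopped.

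\medskip\noindent\textbf{Step 1: traces and rows.} The rate of $g_a$ is
\[
\sigma n^{-2}\sum_i|G_{ia}G_{ai}|^2\le\sigma n^{-1}\sum_iT_{ia}T_{ai}\lesssim q.
\]
The rate of $G_{a\cdot}$ is $\sigma\sum_{i,b}T_{ai}T_{ib}\lesssim1/\sigma$. Since $\tau\le\e^4$, the first two bounds in \eqref{stop} hold strictly with high probability.

\medskip\noindent\textbf{Step 2: the matrix $B$.} For $f$ supported in $U$, the martingale part of $(Bf)_a$ is
\[
-n^{-1}\sum_i\tr\dd V_i\big[(GfG)_{ia}G_{ai}+G_{ia}(GfG)_{ai}\big].
\]
By \eqref{key}, the sum over $a$ of the rates is at most $Cq^{1/2}\sigma^{-2}\|f\|_2^2$. Since $B$ is symmetric, its restriction to $U\times U$ has operator rate at most $Cq^{1/2}\sigma^{-2}$. With high probability, the martingale part therefore has norm at most $\e^5/\sigma$. The integrated drift has norm at most $\tau\sigma\sup_t\|B\|^2\lesssim\e^4\beta^2/\sigma$.

\medskip\noindent\textbf{Step 3: fourth moments.} Put $w=T_{a\cdot}$ and $\Psi=\|w\|_2^2$. The martingale part of $T_{ab}$ is $-2n^{-1}\re\sum_i\tr(\dd V_i\,G_{ib}(G_{ab})^*G_{ai})$. Its rate is at most
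\begin{equation}\label{rateT}
4\sigma T_{ab}\sum_iT_{ai}T_{ib}\lesssim nq\,T_{ab}.
\end{equation}
So the drift of $\Psi$ is at most $6\sigma\langle w,Tw\rangle$. We apply \eqref{nash} to the state at the start of the round, and use $\|w\|_{6/5}\le\|w\|_1^{2/3}\|w\|_2^{1/3}$. The drift is then at most
\[
C\big(\beta\Psi+\sigma^{-1/3}\Psi^{1/3}+\sigma^{-2}|\Lambda|^{-1}\big)\lesssim(\beta+M^{-1/9}+q)Mq\lesssim\beta Mq.
\]

We split the martingale part of $\Psi$ according to whether $w_b$ exceeds $\vartheta=nq^{2/3}$. By \eqref{rateT}, the large entries contribute a rate at most
\[
Cnq\Big(\sum_{w_b>\vartheta}w_b^{3/2}\Big)^2\lesssim q^{1/3}\Psi^2.
\]
For the other entries, put $y_b=w_b\mathbf 1(w_b\le\vartheta)(G_{ab})^*$. Then $|y|^2\le\vartheta\Psi$, and H\"older's inequality gives $\max_i|(Gy)_i|\lesssim\sqrt n\,Mq$. By the first inequality in \eqref{key}, these entries contribute a rate at most
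\[
C\sigma n^{-1}\sum_iT_{ai}|(Gy)_i|^2\lesssim(\vartheta/n)^{1/2}(Mq)^2=q^{1/3}(Mq)^2.
\]
Hence, with high probability, $\Psi$ increases by at most $C\beta\e^4Mq$.

\medskip\noindent\textbf{Step 4: noise in the Dirichlet form.} Let $\xi$ be the martingale part of the matrix of $\cE_U$. Given $\phi$, put $J=1_U[\phi,\cG]1_U$, so that $|J|^2=2\cE_U(\phi)$. Then
\[
(\dd\xi\,\phi)_a=n^{-1}\re\sum_i\gamma_i^{-1}\tr(\dd V_i\,X_{ia}),\qquad X_{ia}=\cG_{ia}(J^*\cG)_{ai}-(\cG J^*)_{ia}\cG_{ai}.
\]
The matrices $X_{ia}$ vanish for $a\notin U$, and $\sum_aX_{ia}=0$. We apply \eqref{dual} to the coefficient of each real coordinate of $V_i$, and then Minkowski's inequality. The operator rate of $\cF^{-1/2}\xi\cF^{-1/2}$ is thus at most the supremum, over $\cF(\phi)\le1$, of
\begin{equation}\label{rateE}
\frac C{\sigma n^2}\sum_i\Big[\frac1\sigma\sum_a|X_{ia}|^2+\Big(\sum_a|X_{ia}|^{6/5}\Big)^{5/3}\Big].
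\end{equation}
We have
\[
|X_{ia}|^2\lesssim n\sigma^2\big(T_{ia}|(J^*\cG)_{ai}|^2+T_{ai}|(\cG J^*)_{ia}|^2\big).
\]
Applying \eqref{key} for each $a$ gives $\sum_{i,a}|X_{ia}|^2\lesssim n^2\sigma^2q^{1/2}|J|^2$. Next, interpolation between $\ell^1$ and $\ell^2$ gives $\|T_{i\cdot}\|_{3/2}\lesssim(Mq/\sigma)^{1/3}$. By H\"older's inequality and $\|\cG\|\le1$,
\[
\sum_i\Big(\sum_a|X_{ia}|^{6/5}\Big)^{5/3}\lesssim n\sigma^2(Mq/\sigma)^{1/3}|J|^2.
\]
As $|J|^2\le4\cF(\phi)$, the quantity \eqref{rateE} is $O(q^{1/3})$. So with high probability,
\begin{equation}\label{noise}
-\e^5\cF\le\xi\le\e^5\cF.
\end{equation}

The drift of $\mathsf c_{ab}$ is at most $C\sigma^{-1}\sum_i\mathsf c_{ai}\mathsf c_{ib}$. Since $(\phi_a-\phi_b)^2\le2(\phi_a-\phi_i)^2+2(\phi_i-\phi_b)^2$, the drift of $\cE_U$ is at most $C\cE_U$. The last bound in \eqref{stop} is therefore not saturated either.

\subsection{Completion of the round}

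By the last expression in \eqref{form}, the drift of the full form $\cE(\phi)$ equals
\[
-\sum_i\frac\sigma{\gamma_i^2}\Big(\sum_b\mathsf c_{ib}(\phi_i-\phi_b)\Big)\Big(\sum_b\mathsf c_{bi}(\phi_i-\phi_b)\Big)\ge-\sum_i\frac\sigma{\gamma_i^2}(\cL\phi)_i^2.
\]
The inequality holds because $(\cL\phi)_i$ is the mean of the two brackets. Thus the asymmetry of the conductances has the favorable sign.

Let $e_i=\sum_b(\mathsf c_{ib}+\mathsf c_{bi})(\phi_i-\phi_b)^2$. By Cauchy--Schwarz and \eqref{stop},
\[
(\cL\phi)_i^2\lesssim\sigma e_i,\qquad(\cL(t)\phi-\cL(0)\phi)_i^2\lesssim\e^2\sigma\big(e_i(t)+e_i(0)\big).
\]
Also $\sum_ie_i(t)\lesssim\cF(\phi)$. So freezing the drift at $t=0$ costs $O(\e^5)\cF(\phi)$ after integration in time.

The sets $U$ of one color are disjoint, so the sum of their forms $\cF$ is at most $\cE+\cR\lesssim\cE$. Together with \eqref{noise}, this shows that the whole round changes $\cL$ into
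\[
\cL'\ge(1-C\e^5)\cL-\cL\mathsf D\cL.
\]
Here $\mathsf D$ is diagonal, equal to $\sigma\tau\gamma_i^{-2}$ on the boxes of the round and to $0$ elsewhere. Since $\|\cL^{1/2}\mathsf D\cL^{1/2}\|\lesssim\e^4$, inversion gives
\[
(\cL')^{-1}\le(1+C\e^5)\cL^{-1}+\mathsf D.
\]
On the other hand, \eqref{flow} and \eqref{stop} give $(\mu')^{-1}=\mu^{-1}+\mathsf D+O(\e^5/\sigma)$. This proves (G4) with the bounds \eqref{cost}.

Steps 1--3 and the disjointness of the sets $U$ give (G1)--(G3). Finally, $|\zeta_a-\sigma_ag_a|\lesssim\sigma q^{1/2}$ at the end of the round, so Lemma \ref{lem:tune} applies. \qed

\section{Proof of Lemma \ref{lem:repair}}\label{sec:repair}

In this section, $X\preceq Y$ means $X\le\e^{-C}Y$, where $C$ is an absolute constant independent of $\theta$. Since $\theta$ is small, each such factor is dominated by any of the fixed powers of $q$ below. The hypotheses of the lemma give
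\[
n\preceq1,\qquad q\asymp M^{-1/3},\qquad\sigma_*/\sigma\le\sigma\preceq q^3.
\]

Consider a change of state that closes a set $Z$ and leaves $\zeta$ unchanged on $A'=A\setminus Z$. We call it \emph{small} if $\Delta=G'-G$ satisfies, on $A'\times A'$,
\begin{equation}\label{small}
|\Delta_{ab}|\preceq q^{1/2},\qquad\sigma\big(|\Delta_{a\cdot}|^2+|\Delta_{\cdot a}|^2\big)\preceq q^{1/4},\qquad\sigma^2|\Delta|^2+\sigma|Z|\preceq q^{-1/2}.
\end{equation}
A repair move will consist of at most $\e^{-5}$ small changes, so its cumulative change is small at every stage. In particular $\sum_b|\Delta_{ab}|^4\preceq q^{5/4}/\sigma$, and throughout the move
\begin{equation}\label{during}
|\zeta_a-\sigma g_a|\le\sigma q^{2/5},\qquad\|T_{a\cdot}\|_2^2\le\mathfrak t+\e^5Mq.
\end{equation}

The move closes at most $M^2$ blocks. A connected set of about $M^3$ blocks meets $O(1)$ of the sets $Q^\circ$. If it is closed, it thus consists of $O(M^2)$ newly closed blocks and parts of $O(M^2)$ old holes. This allows only $O(M^{5/2})$ blocks. So holes stay below the size $M^3$, and all intermediate states are admissible.

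\subsection{Closing a set of blocks}

To \emph{close} $Z\subset A\cap Q^\circ$, we run, for $0\le t\le1$ and $i\in Z$,
\[
\dd K_{ii}=\dd V_i,\qquad\zeta_i(t)=(1-t)\zeta_i(0),
\]
where $V_i(t)$ has variance $(\sigma-\sigma_*)t$. We keep the indices in $Z$ in $G(t)$ until the end. Then
\begin{equation}\label{close}
\dd G=-G\,\dd V\,G+G\mathsf FG\,\dd t,\qquad\mathsf F_i=\big((\sigma-\sigma_*)g_i(t)-\zeta_i(0)\big)\mathbf 1(i\in Z).
\end{equation}

\begin{lemma}\label{lem:close}
If $\sigma|Z|\lesssim q^{-1/2}$, then closing $Z$ is a small change with high probability.
\end{lemma}

\begin{proof}
Put $\Delta=G(t)-G(0)$. Stop when $\|V\|$ reaches $M$, or when, for some $a,b\in U$, $|\Delta_{ab}|$ reaches $q^{2/5}$ or $\sigma|\Delta_{a\cdot}|^2$ reaches $q^{1/5}$. With $Y=V+t\zeta(0)1_Z$, we have $\Delta=-G(0)(Y-YG(t)Y)G(0)$. So before stopping, $\Delta$ is negligible outside $U\times U$. We also have $|\mathsf F_i|\lesssim\sigma q^{2/5}$ and
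\begin{equation}\label{Zmass}
\|T_{a\cdot}(t)\|_1\lesssim\frac1\sigma,\qquad\|T_{a\cdot}(t)\|_2^2\preceq\frac q\sigma,\qquad\sum_{i\in Z}T_{ai}(t)\preceq\frac{q^{1/4}}\sigma.
\end{equation}
The last bound follows from the second by Cauchy--Schwarz. From \eqref{close} and \eqref{Zmass} we obtain the following bounds, in the sense of $\preceq$:
\[
\begin{array}{l|ccc}
&\Delta_{ab}&\sigma^{1/2}\Delta_{a\cdot}&\sigma\Delta\\\hline
\text{rate}&q&q^{1/4}&q^{-1/2}\\
\text{norm of the drift}&q^{2/5+1/4}&q^{2/5-1/8}&q^{2/5-1/2}
\end{array}
\]
By \eqref{mart}, with high probability the process is not stopped and \eqref{small} holds.
\end{proof}

\subsection{Inserting a rank-one matrix}

\begin{lemma}\label{lem:rank}
Let $v$ be supported on closed blocks within distance $r/2$ of one block of $Q$. There is a set $Z\subset A\cap Q^\circ$ with $\sigma|Z|\lesssim q^{-1/2}$ such that, with conditional probability at least $c$, the following holds after closing $Z$: for every $\lambda\in\mathbb R$, adding $\lambda vv^*$ to $K$ is a small change.
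\end{lemma}

\begin{proof}
Put $\psi=1_A\mathbf Gv$ and $\chi=1_A\mathbf G^*v$. If $\psi=0$, or if $v$ is not orthogonal to the kernel of $K-E-\zeta$, the rank-one formula at $E+\mathrm i0$ shows that $G$ does not change. We then take $Z=\emptyset$. Otherwise,
\begin{equation}\label{rankone}
G'-G=-\frac{\lambda\,\psi\chi^*}{1+\lambda\langle v,\mathbf Gv\rangle},\qquad\im\langle v,\mathbf Gv\rangle=\sum_a\gamma_a\|\psi_a\|^2=\sum_a\gamma_a\|\chi_a\|^2.
\end{equation}
So $\|\psi\|\asymp\|\chi\|$, and the coefficient of $\psi\chi^*$ is $O(\sigma^{-1}\|\psi\|^{-2})$, uniformly in $\lambda$. Normalize $v$ so that $\|\psi\|=1$ before the closing. It suffices to show that, after the closing,
\begin{equation}\label{goal}
\max_{a\in A\setminus Z}\big(\|\psi_a\|^2+\|\chi_a\|^2\big)\preceq\sigma q^{1/2}\qquad\text{and}\qquad\|1_{A\setminus Z}\psi\|\gtrsim1.
\end{equation}
Indeed, \eqref{small} then follows from \eqref{rankone} in the new state.

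Put $p_a=\|\psi_a(0)\|^2$ and $w=T(0)p+q^{3/4}$. Let $Z$ consist of the blocks where $p_a>\sigma q^{1/2}$ or $(T(0)p)_a>q^{1/2}$, together with the blocks defined in the same way from $\chi$ and the transpose of $T(0)$. Markov's inequality gives $\sigma|Z|\lesssim q^{-1/2}$, and Lemma \ref{lem:CT} gives $Z\subset Q^\circ$.

During the closing, $y=\psi(t)-\psi(0)$ satisfies
\[
\dd y=-G\,\dd V\psi+G\mathsf F\psi\,\dd t.
\]
Since $y=-G(0)Y\psi(t)$, it is negligible outside $U$. Stop as in Lemma \ref{lem:close}, and also when $\|y_a\|^2$ reaches $\e^{-3}\sigma w_a$ for some $a\in U$. Until then, \eqref{Zmass} gives
\[
\|1_Zy\|^2\preceq q^{1/4},\qquad\sum_{i\in Z}T_{ai}(t)\|y_i\|^2\preceq\sigma\|T_{a\cdot}(t)\|_2\|T(0)p\|_2+q\preceq q.
\]
The rate of $y_a$ is therefore
\[
(\sigma-\sigma_*)\sum_{i\in Z}T_{ai}(t)\|\psi_i(t)\|^2\lesssim\sigma\Big((T(0)p)_a+\max_i|\Delta_{ai}|^2+\sum_{i\in Z}T_{ai}(t)\|y_i\|^2\Big)\lesssim\sigma w_a.
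\]
The squared norm of its drift is $\preceq\sigma q^{4/5+1/4}$. Hence, with high probability, $\|y_a\|^2\lesssim\e^{-2}\sigma w_a$ at all times. Outside $Z$ we have $w_a\le2q^{1/2}$. The same argument applies to $\chi$, and this proves the first part of \eqref{goal}.

For the second part, consider $y(t)+G(0)V(t)\psi(0)$. Its rate is at most
\[
C\sum_{i\in Z}\big(\sigma|\Delta_{\cdot i}|^2p_i+\|y_i\|^2\big)\preceq q^{1/5},
\]
and its drift has norm $\preceq q^{2/5-1/4}$. So it is $o(1)$ with high probability. The centered Gaussian vector $\mathsf g=1_{A\setminus Z}G(0)V(1)\psi(0)$ satisfies, by \eqref{ward} and \eqref{Zmass},
\[
\E\|\mathsf g\|^2=(\sigma-\sigma_*)\sum_{i\in Z}p_i\sum_{a\in A\setminus Z}T_{ai}(0)\gtrsim\sum_{i\in Z}p_i.
\]
By the Paley--Zygmund inequality and the symmetry $\mathsf g\mapsto-\mathsf g$, with probability at least $c$,
\[
\|1_{A\setminus Z}\psi(0)-\mathsf g\|^2\ge\|1_{A\setminus Z}\psi(0)\|^2+\tfrac12\E\|\mathsf g\|^2\gtrsim1.\qedhere
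\]
\end{proof}

\subsection{Completion of the round}

We can now define the repair move. First close all blocks within distance $r$ of the pending blocks of $Q$. Then treat these pending blocks one at a time. The restriction of $H-K$ to the block row and column of such a block has rank at most $2n$. By the spectral theorem, it is a sum of terms $\lambda vv^*$ as in Lemma \ref{lem:rank}. There are at most $\e^{-3}$ terms in total. For each term, repeat the closing of Lemma \ref{lem:rank} until its conclusion holds, and then insert the term.

The move fails if some closing is not a small change, or if more than $\e^{-4}$ closings are needed. By Lemmas \ref{lem:close} and \ref{lem:rank} and a binomial tail bound, this has conditional probability at most $e^{-1/\e}$.

Each move thus makes a small change or no change. Properties (G1)--(G3) follow from \eqref{small}, \eqref{during} and Schur's test.

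For (G4), let $\phi$ be a function on the new active set $A'$. Let $h$ be the minimizer in the corresponding reference form $\cR'(\phi)$. Extend $\phi$ to a function $\tilde\phi$ on $A$ by giving it the value $h_U$ on the set $Z$ closed by the move at $Q$. By \eqref{form},
\begin{equation}\label{Erepair}
\cE(\tilde\phi)\le(1+\e^5)\cE'(\phi)+C\e^{-5}\sum_Q\sum_{a\in U\cap A'}\omega_a(\phi_a-h_U)^2,
\end{equation}
where
\[
\omega_a=\sigma^2\Big(|\Delta_{a\cdot}|^2+|\Delta_{\cdot a}|^2+\sum_{i\in Z}(T_{ai}+T_{ia})\Big).
\]
On each $U$ we have $\|\omega\|_\infty\preceq\sigma q^{1/4}$ and $\|\omega\|_1\preceq q^{-1/2}$. Since $\sigma\preceq q^3$, it follows that $\|\omega\|_{3/2}\preceq q^{3/4}$.

Split $\phi_a-h_U=(\phi_a-h_a)+(h_a-h_U)$, and use H\"older's inequality and \eqref{sob} for the second term. The last term of \eqref{Erepair} is then $\preceq q^{1/4}\cR'(\phi)$. Moreover, $\cR'(\phi)\le\cR(\tilde\phi)\lesssim\cE(\tilde\phi)$. Hence $\cE'(\phi)\ge(1-2\e^5)\cE(\tilde\phi)$. By duality, $(\cL')^{-1}\le(1+C\e^5)\cL^{-1}$ on functions supported in $A'$ with zero sum. This gives (G4), because $\mu$ changes by a factor $1+O(q^{2/5})$. Lemma \ref{lem:tune} completes the round. \qed

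\section{Proof of Lemma \ref{lem:init}}\label{sec:init}

Let $\Pi$ be the orthogonal projection onto functions that are constant on blocks. The matrix $H^0$ has variance profile $S^0=S-\sigma_0\Pi$, with row sums $1-\sigma_0$. Let $T^0$ and $B^0$ be the compressions of $(1-S^0)^{-1}$ and $m^2(1-m^2S^0)^{-1}$ to the range of $\Pi$, viewed as matrices on $\Lambda$. Their entries decay exponentially.

\medskip\noindent\textbf{Step 1: deterministic bounds.} The matrix $S^0-\frac{c_0}2\Pi$ has nonnegative entries, so $S^0\ge-1+c_0/2$ as a form. Since $|m^2-1|\gtrsim1$, we get $\|B^0\|\le C$, with $C$ independent of $\sigma_0$.

Assumption \ref{ass}(ii) and (iii) give
\[
1-\sigma_0-S^0\ge c\,[(1-\Pi)\oplus\nabla^*\nabla],
\]
where $\nabla^*\nabla$ acts on the range of $\Pi$. Hence $T^0\le(\sigma_0+c\nabla^*\nabla)^{-1}$. With $\mu^0=\sigma_0(\im m)^2$ and $\cL^0=\mu^0(1-\sigma_0T^0)$, this yields
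\begin{equation}\label{L0}
(\cL^0)^{-1}\le(\mu^0)^{-1}+\tfrac12\varrho_0\Theta,
\end{equation}
with $\varrho_0$ independent of $\sigma_0$.

\medskip\noindent\textbf{Step 2: the resolvent of $H^0$.} Let $G=(H^0-E-\sigma_0m)^{-1}$. Then $\|G\|\lesssim1$ and $G=m-m(H^0+(1-\sigma_0)m)G$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\E G_{xy}F=m\delta_{xy}\E F+m\sum_ws^0_{xw}\,\E\big[(G_{ww}-m)G_{xy}F-G_{wy}\,\partial F/\partial H^0_{wx}\big].
\end{equation}
The Poincar\'e inequality gives $\operatorname{Var}G_{xx}\lesssim1/n$. Taking $F=1$, we find that $\nu_x=\E G_{xx}$ satisfies
\[
\nu_x-m=m\nu_x(S^0(\nu-m))_x+O(1/n).
\]
Equivalently, $-1/\nu_x=E+\sigma_0m+(S^0\nu)_x+O(1/n)$. Thus $\im\nu_x\gtrsim1$ and $\im\nu_x\ge|\nu_x|^2(S^0\im\nu)_x$. By Cauchy--Schwarz, $\delta_1=\max_x|\nu_x-m|/\sqrt{\im\nu_x}$ satisfies $\delta_1\le\sqrt{1-\sigma_0}\,\delta_1+C/n$. Therefore $\E|G_{xx}-m|\lesssim n^{-1/2}$.

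Now take $F=\overline{G_{xy}}$ and $F=G_{yx}$ in \eqref{ibp}. This gives
\[
\E|G_{xy}|^2=\delta_{xy}+\sum_ws^0_{xw}\E|G_{wy}|^2,\qquad\E G_{xy}G_{yx}=m^2\Big(\delta_{xy}+\sum_ws^0_{xw}\E G_{wy}G_{yw}\Big),
\]
up to errors whose absolute sums over $y$ are $O(n^{-1/2})$. So the means of $g_a,T_{ab},B_{ab}$ are within $O(n^{-1/2})$ of $m,T^0_{ab},B^0_{ab}$. These three quantities are $O(n^{-1/2})$-Lipschitz functions of $H^0$ in the Hilbert--Schmidt norm. By Gaussian concentration, each is within $n^{-1/3}$ of its mean outside an event of probability $e^{-cn}$.

\medskip\noindent\textbf{Step 3: removal of the exceptions.} Put $\ell_0=(\log n)^2$, and restrict $H^0$ to the cube of radius $3\ell_0$ around $a$. Let $\Omega_a$ be the event that one of the following occurs for this restriction:
\begin{itemize}
\item some off-diagonal block has norm greater than $C_0$;
\item one of $g_a,T_{ab},B_{ab}$, with $|b-a|\le\ell_0$, differs from $m,T^0_{ab},B^0_{ab}$, respectively, by more than $n^{-1/4}$.
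\end{itemize}
If the first alternative does not occur, the restricted resolvent decays exponentially at a constant rate, by the proof of Lemma \ref{lem:CT}. The restriction then changes the three quantities by $O(e^{-c\ell_0})$, provided the blocks crossing the boundary are bounded too. Step 2 and the standard norm bound for Gaussian matrices give $\P(\Omega_a)\le e^{-cn}$.

We avoid all the events $\Omega_a$ by a sequential procedure, in the spirit of \cite{Beck}. Assign each independent block $H^0_{ab}$ to one of its two indices, and inspect the indices in order. At each index, accept the assigned entries if they multiply the conditional probability of no $\Omega_a$ by more than $e^{\sqrt n}$. Otherwise, replace them by acceptable values and declare the index pending. By Markov's inequality, this happens with conditional probability at most $(7\ell_0)^de^{-\sqrt n}\le e^{-1/\e}$.

At the end, the conditional probability of each $\Omega_a$ is at most $\exp(-cn+(7\ell_0)^d\sqrt n)<1$. So no $\Omega_a$ occurs for the resulting matrix $K$.

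Take $\zeta=\sigma_0m$. For this state, exponential decay gives
\[
|g_a-m|\lesssim n^{-1/4},\qquad\|T_{a\cdot}\|_2\lesssim1,\qquad\|B-B^0\|\le n^{-1/5}.
\]
Expanding $\phi_a-\phi_b$ along paths, and using $\cL^0\gtrsim\nabla^*\nabla$, we also get $\cL\ge(1-n^{-1/5})\cL^0$. Since $n^{-1/4}\le q^{2/5}$, Lemma \ref{lem:tune} applies. Together with \eqref{L0} and $\beta/\sigma\ge\sigma^{-1/2}$, this gives the stated bounds for small $\sigma_0$. \qed

\section{Proof of Theorems \ref{thm:law}--\ref{thm:ac}}\label{sec:final}

Let $z\in\mathbf D_L$ and $\eta=\im z$. Choose $E$ and $\sigma_*\asymp\eta$ such that $z=E+\sigma_*m$, where $m=m(E+\mathrm i0)$. Then $|m-m(z)|\lesssim\eta$. From now on $G=G(z)$, and $G_*$ denotes the resolvent of the state in Theorem \ref{thm:state}. The law of $H$ is invariant under block translations, so estimates on $G$ may be averaged over blocks.

The diagonal entries of $H$ have densities bounded by $C\sqrt n$. We use two classical consequences, valid for $H$ and its minors \cite{AM,AW}. Wegner's estimate says that the expected number of eigenvalues in an interval $I$ is at most $C\sqrt n\,N|I|$. The a priori fractional moment bound says that $\E|G_{xy}(z)|^{1/2}\lesssim n^{1/4}$ for all $x,y$ and all $z\in\mathbb C_+$.

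\subsection{Removal of a spectral window}

For $\alpha\in(0,1)$, let $\wh H$ be obtained from $H$ by moving all eigenvalues in $[E-\alpha\eta,E+\alpha\eta]$ to $E+\eta$. Put $\wh G=(\wh H-z)^{-1}$ and $\wh G_*=(\wh H-E-\zeta)^{-1}$. By Wegner's estimate and Theorem \ref{thm:state},
\[
\mathsf w:=\frac{\operatorname{rank}(\wh H-H)+\operatorname{rank}(H-K)}{N\eta}\qquad\text{satisfies}\qquad\E\mathsf w\lesssim\sqrt n\,\alpha+\eta n^{-D}.
\]
Both $G-\wh G$ and $G_*-1_A\wh G_*1_A$ have rank at most $N\eta\,\mathsf w$ and norm $O(1/\eta)$. We also have $1_A\wh G_*=(1_A+1_A\wh G_*\zeta)(\wh H-E)^{-1}$, where the first factor is bounded by Ward's identity. Comparing functions of $H$, we obtain, for every vector $v$,
\begin{equation}\label{compare}
\|1_A\wh G_*v\|\lesssim\alpha^{-1}\|Gv\|,\qquad\|\wh Gv\|=\|\wh G^*v\|\lesssim\|Gv\|.
\end{equation}

For $a\in A$ we have $\eta|(G_*)_{\cdot a}|^2\gtrsim1$. By the rank bound, the same holds for $1_A\wh G_*$, except at $O(\mathsf w|\Lambda|)$ blocks. Since $\im G_{[a]}=\eta|G_{\cdot a}|^2$, \eqref{compare} gives
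\begin{equation}\label{lower}
\frac1{|\Lambda|}\sum_a\P\big(a\in A,\ \im G_{[a]}\le c\alpha^2\big)\lesssim\sqrt n\,\alpha+\eta n^{-D}.
\end{equation}

\subsection{Proof of \eqref{UI}}

Write $G_{xx}=(H_{xx}-w_x)^{-1}$ with $w_x=z+\langle h,G^{(x)}h\rangle$. Here $h$ is the off-diagonal part of column $x$, and $G^{(x)}$ is the resolvent of the minor. The variable $w_x$ is independent of $H_{xx}$, and $\im G_{xx}\le1/\im w_x$. Integrating over $H_{xx}$ gives
\begin{equation}\label{tail}
\E\big[\im G_{xx}\,\mathbf 1(\im G_{xx}>\lambda)\big]\lesssim\sqrt n\ \P(\im w_x<1/\lambda).
\end{equation}

Let $\Xi$ denote any random variable with $\P(\Xi>t)\le n^Ct^{-c}$, where the exponents are absolute. We claim that
\begin{equation}\label{chain}
\im w_x\le\Xi\im G_{xx},\qquad\text{and}\qquad\im G_{yy}\le\Xi\im w_x\quad\text{if }s_{xy}\ge c_0/n.
\end{equation}
The first bound, and the case $y=x$ of the second, follow from $\im G_{xx}=|H_{xx}-w_x|^{-2}\im w_x$ and the fractional moment bound.

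For $y\ne x$, the identity $Ge_y=G^{(x)}e_y+(G_{xy}/G_{xx})Ge_x$ gives
\[
\im G_{yy}\le2\im G^{(x)}_{yy}+2|G_{xy}|^2\im w_x.
\]
By Cauchy--Schwarz, $\im w_x\ge|\langle e_y,(\im G^{(x)})h\rangle|^2/\im G^{(x)}_{yy}$. Given the minor, this inner product is a complex Gaussian variable with variance at least $s_{xy}(\im G^{(x)}_{yy})^2$. This proves \eqref{chain}.

Now fix $W$. Since $\im w_x\ge\eta$, the probability in \eqref{tail} vanishes unless $\eta<1/\lambda$. By Theorem \ref{thm:state} and \eqref{lower}, some block $b$ within distance $\rho$ of the block of $x$ has $\im G_{[b]}>c\alpha^2$, outside an event of probability
\[
o_{\rho\to\infty}(1)+C\rho^d(\sqrt n\,\alpha+\eta).
\]
By Assumption \ref{ass}, each site of such a block is joined to $x$ by a fixed path of $O(\rho)$ steps, each with variance at least $c_0/n$. Apply \eqref{chain} along these paths. Then let $\lambda\to\infty$, $\alpha\to0$ and $\rho\to\infty$, in this order. It follows that $\P(\im w_x<1/\lambda)\to0$ uniformly in $L,z,x$. By \eqref{tail} and \eqref{chain}, this proves \eqref{UI}.

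\subsection{Proof of \eqref{law}}

Put $Y=N^{-1}\tr\im G$ and $Y'=N^{-1}\tr(1_{A^c}\im G)$. Using \eqref{chain} within a single block, together with \eqref{lower} and $\P(a\notin A)\le n^{-D}$, we get
\[
\P(\im w_x<1/\lambda)\lesssim n^C\lambda^{-c}+n^{-D}.
\]
Take $\lambda=n^{D/2}$ in \eqref{tail}. For large $D$, this gives $\E Y'\le n^{-4}$.

Now take $\alpha=1/n$. Let $X$ be $N^{-1}$ times the trace norm of $G_*-1_AG1_A$. We have
\[
\wh G_*-\wh G=\wh G_*(\zeta-\sigma_*m)\wh G,
\]
where $\zeta-\sigma_*m$ is $O(\delta\eta)$ on $A$ and $O(\eta)$ on $A^c$. The rank bounds, Cauchy--Schwarz in the Hilbert--Schmidt norm, and \eqref{compare} give
\[
X\lesssim\mathsf w+\delta\sqrt{(1+\mathsf w)Y}+n\sqrt{YY'}.
\]
Also $Y\lesssim1+X+Y'$. Taking expectations, we conclude that
\begin{equation}\label{trace}
\E Y\lesssim1,\qquad\E X\lesssim\delta+n^{-1/2}.
\end{equation}
The trace norm dominates the sum of the moduli of the diagonal entries. Hence $|\Lambda|^{-1}\sum_{a\in A}|G_{[a]}-m|\le X+\delta$. The closed blocks contribute $O(n^{-D}+\E Y')$ to the left side of \eqref{law}. This completes the proof of Theorem \ref{thm:law}. \qed

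\subsection{Proof of Theorem \ref{thm:deloc}}

We use the preceding results with $\kappa/2$ in place of $\kappa$. Let $\eta=(\log N)^{C_*}/N$ and $\lambda=\frac12\log N$. If $|\psi_k(x)|^2>2\lambda\eta$, then $\im G_{xx}(E+\mathrm i\eta)>\lambda$ whenever $|E-\lambda_k|\le\eta$. Therefore
\[
\sum_{|\lambda_k|\le2-\kappa}|\psi_k(x)|^2\mathbf 1\big(|\psi_k(x)|^2>2\lambda\eta\big)\le\int_{|E|\le2-\kappa/2}\im G_{xx}\,\mathbf 1(\im G_{xx}>\lambda)\,\dd E,
\]
and \eqref{deloc} follows from \eqref{UI}.

For \eqref{que}, subtract from $f$ its mean, and take $\eta=N^{-5/6}$. In the final state,
\[
\tr(f\im G_*\,f\im G_*)=\frac n2\langle f,(T-\re B)f\rangle,\qquad|\langle u,f\rangle|\lesssim\delta|\Lambda|+|A^c|,
\]
with the inner products taken over $A$. By \eqref{nash} and (G3),
\[
\frac\eta N\,\E\tr(f\im G_*\,f\im G_*)\lesssim\beta+\eta N^{2/3}+\delta^2+n^{-D}\le n^{-c}.
\]
Next, $\eta N^{-1}\tr|G-G_*|^2\lesssim X+Y'$. By \eqref{trace} and Cauchy--Schwarz, the bound $n^{-c}$ therefore also holds with $G$ in place of $G_*$, for a smaller absolute exponent $c$. Finally,
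\[
\eta\tr(f\im G\,f\im G)\ge\sum_k\frac{\eta^3\,|\langle\psi_k,f\psi_k\rangle|^2}{|\lambda_k-z|^4}.
\]
Integrating over $|\re z|\le2-\kappa/2$ proves \eqref{que}. \qed

\subsection{Proof of Theorem \ref{thm:ac}}

Almost surely, the entries of $H$ on $\Z^d$ are $O(\sqrt{\log(2+|x|)})$. Finitely supported vectors are then analytic vectors, so $H$ is essentially self-adjoint on them. Couple the matrices on the tori with $H$ so that they agree on growing cubes. They converge to $H$ in the strong resolvent sense. Hence \eqref{UI} passes to $\Z^d$, uniformly in $0<\eta\le W^{-d}$.

Let $I=(-2+\kappa,2-\kappa)$. As $\eta\downarrow0$, the measures $\pi^{-1}\im G_{xx}(E+\mathrm i\eta)\,\dd E$ converge weakly to the spectral measure $\nu_x$ of $e_x$. Every weak limit of $\min\{\im G_{xx},\lambda\}\,\dd E$ is absolutely continuous. By Fatou's lemma,
\[
\E\,\nu_x^{\rm sing}(I)\le\liminf_{\eta\downarrow0}\frac1\pi\int_I\E\big(\im G_{xx}(E+\mathrm i\eta)-\lambda\big)_+\,\dd E.
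\]
The right side tends to $0$ as $\lambda\to\infty$. So almost surely no $\nu_x$ has singular mass in $I$.

The second term in \eqref{UI} shows that, almost surely, $\im G_{xx}(E+\mathrm i0)>0$ for almost every $E\in I$. Hence $I$ lies in the spectrum. \qed

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993), 245--278.
\bibitem{AW} M. Aizenman and S. Warzel, \emph{Random Operators}, Graduate Studies in Mathematics 168, AMS, 2015.
\bibitem{Beck} J. Beck, An algorithmic approach to the Lov\'asz local lemma I, \emph{Random Structures Algorithms} 2 (1991), 343--365.
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint, 2025.
\bibitem{DYYY2} S. Dubova, K. Yang, H.-T. Yau and J. Yin, Delocalization of two-dimensional random band matrices, arXiv:2503.07606.
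\bibitem{DYYY3} S. Dubova, F. Yang, H.-T. Yau and J. Yin, Delocalization of non-mean-field random matrices in dimensions $d\ge3$, arXiv:2507.20274.
\bibitem{ER} L. Erd\H{o}s and V. Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.
\bibitem{FYY} J. Fan, F. Yang and J. Yin, A block reduction method for random band matrices with general variance profiles, arXiv:2507.11945.
\bibitem{LY} X. Lai and F. Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.
\bibitem{O} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint, September 2026, github.com/openai/math.
\bibitem{vSW} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} 24 (2019).
\bibitem{YYY1} F. Yang, H.-T. Yau and J. Yin, Delocalization and quantum diffusion of random band matrices in high dimensions I: Self-energy renormalization, preprint, 2021.
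\bibitem{YYY2} F. Yang, H.-T. Yau and J. Yin, Delocalization and quantum diffusion of random band matrices in high dimensions II: $T$-expansion, arXiv:2107.05795.
\bibitem{YY} H.-T. Yau and J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
\end{thebibliography}

\end{document}
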